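\documentclass[12pt]{article}
\usepackage{mathtools,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\SU}{\mathrm{SU}(1,1)}
\newcommand{\unif}{\mathrm{unif}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\let\eps\varepsilon
\let\phi\varphi
\let\le\leqslant
\let\ge\geqslant

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
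\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Absolutely continuous spectrum for one-dimensional Schr\"odinger
operators with a sum of two periodic measures as potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a one-dimensional Schr\"odinger operator has absolutely
continuous spectrum whenever its potential is the sum of two periodic real
measures. Neither regularity of the measures nor an arithmetic condition on
the periods is required. The absolutely continuous spectrum fills the
positive half-line up to a set of density zero. The result applies in
particular to two incommensurate Dirac combs.

MSC2020: 34L40, 34L05, 37C55, 81Q10

Key words: Schr\"odinger operators, absolutely continuous spectrum,
quasiperiodic potential, measure potential
\end{abstract}

\section{Introduction}

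This paper is concerned with the operator
\[
  H_\mu=-\Delta+\mu,\qquad \mu=\mu_1+\mu_2,
\]
in $L_2(\R)$, where $\mu_1$ and $\mu_2$ are periodic real measures with
incommensurate periods. These are the simplest quasiperiodic potentials.
We ask whether $H_\mu$ must have absolutely continuous spectrum, as it does
when only one of the summands is present.

For analytic quasiperiodic potentials with Diophantine frequencies, Dinaburg
and Sinai \cite{DSi} found absolutely continuous spectrum at high energies,
and Eliasson \cite{El} showed that there is no other spectrum there. For two
frequencies, the work in \cite{AFK,HY} yields absolutely continuous spectrum
without an arithmetic condition, still in the analytic class. The underlying
reducibility theory has been extended to cocycles with sufficiently many
derivatives; see \cite{CCYZ} for Diophantine and \cite{AF} for arbitrary
frequencies.

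For rough potentials the known results point the other way. A generic
continuous quasiperiodic potential produces no absolutely continuous spectrum
\cite{DL}, and the same holds for aperiodic Delone measures of finite local
complexity \cite{KLS}. On the lattice, a single jump of the sampling function
destroys the absolutely continuous spectrum at every coupling \cite{DK}; see
\cite{JLS} for recent localization results in that setting. Rough sums
$\mu_1+\mu_2$ were studied in \cite{DSt,Se} and by Seifert and Vogt
\cite{SV}, who excluded eigenvalues for strongly Liouville ratios of the
periods. To our knowledge it has remained open whether such sums have
absolutely continuous spectrum, even for two step functions or two Dirac
combs and for any given irrational ratio.

We show that the answer is always yes. More precisely, for all
$k\in[k_0,k_0+1]$ outside a set of measure $O(k_0^{-1/16})$, all solutions of
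$H_\mu u=k^2u$ are bounded, and at these energies the spectrum is purely
absolutely continuous of multiplicity two (Theorem~\ref{thm:main}). The bound
does not depend on the arithmetic nature of the ratio of the periods. A
similar statement holds inside each band of $H_{\mu_2}$ if $\mu_1$ is small
(Theorem~\ref{thm:small}).

The starting point is the main idea of \cite{SV}. A measure acts on solutions
only through its integrals against products of solutions, and these products
are Lipschitz continuous. Sliding $\mu_2$ along $\mu_1$ by $\theta$ is
therefore a perturbation of size $O(\theta)$, although it need not be small
in total variation. We carry this one order further: the derivative with
respect to $\theta$ is of bounded variation. This allows us to compare the
potential with its translates, as in Gordon's argument, at every scale of the
continued fraction expansion and for every ratio. The outcome is an upper
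bound on solutions, where Gordon's argument gives a lower bound.

The comparison leads to a boundedness theorem for cocycles that need not be
$C^1$ (Proposition~\ref{prop:bounded}). Its proof uses three known devices.
Passing to an elliptic iterate of the cocycle and exploiting that it almost
commutes with the other iterates goes back to \cite{FK,AFK}, and is central
in \cite{AF}. Estimating derivatives of the iterates on their natural scale
is part of the renormalization method of \cite{AK}. Summing variations along
an orbit is Denjoy's argument.

\medskip

We now fix the setting. All measures used as potentials are real, locally
finite and satisfy
\[
  \norm{\mu}_\unif:=\sup_{a\in\R}\abs{\mu}((a,a+1])<\infty .
\]
Then $H_\mu$ is the self-adjoint operator associated with the form
$\int\abs{u'}^2+\int\abs{u}^2\,d\mu$ on $W_2^1(\R)$. A \emph{solution} of
$H_\mu u=zu$ is a continuous function satisfying $u''=u\mu-zu$ in the sense
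of distributions. The transfer matrix $T_{\mu,z}(x,y)$ maps $(u(y),u'(y))$ to
$(u(x),u'(x))$ and has determinant $1$. For these facts see \cite{BR} and
\cite[Sections~3 and~4]{SV}.

Let $\mu_1$ have period $\alpha>0$ and let $\mu_2$ have period $1$. We put
$\mu^\theta:=\mu_1+\mu_2(\cdot+\theta)$ and
\[
  \B(\mu_1,\mu_2):=\Bigl\{E\in\R;\
  \sup_{\theta,x,y\in\R}\norm{T_{\mu^\theta,E}(x,y)}<\infty\Bigr\}.
\]
This is an $F_\sigma$ set.

\smallskip

\textit{Notation.} A prime denotes the right derivative. Matrices carry the
operator norm, and $\abs{S}$ is the Lebesgue measure of $S\subseteq\R$. We
write $a\lesssim b$ or $a=O(b)$ if $\abs a\le Cb$; the dependence of $C$ is
specified in each section. The group $\SU$ consists of the matrices
$\bigl(\begin{smallmatrix}a&b\\ \bar b&\bar a\end{smallmatrix}\bigr)$ with
$\abs a^2-\abs b^2=1$. We set $D:=\diag(i,-i)$ and $R(\phi):=e^{\phi D}$.

\smallskip

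In Section~2 we reduce the eigenvalue equation to a cocycle and determine its
regularity. Section~3 contains estimates on the derivatives of the iterates.
In Section~4 we deduce that the iterates are bounded for most values of a
parameter. The main theorem and its consequences are in Section~5, and
Section~6 discusses to what extent the result can be improved.

\section{Sliding one measure along the other}

The following class of functions describes the dependence on $\theta$.

\begin{definition}
A $1$-periodic scalar or matrix valued function $F$ belongs to $\W$ if it is
Lipschitz continuous and $F'$ is of bounded variation. We write $\Var F'$ for
the variation of $F'$ over one period.
\end{definition}

Integration against a measure preserves this class, and so do time-ordered
products.

\begin{lemma}\label{lem:dyson}
Let $\rho$ be a measure on $(0,\ell]$ of total variation $m<\infty$. Let
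$\Gamma(t,\theta)$ be continuous and matrix valued, with
$\Gamma(t,\cdot)\in\W$ and
\[
  \norm{\Gamma}\le\gamma_0,\qquad \norm{\partial_\theta\Gamma}\le\gamma_1,
  \qquad \Var\partial_\theta\Gamma(t,\cdot)\le\gamma_2\qquad(0<t\le\ell).
\]
Define
\begin{equation}\label{eq:dyson}
  U(\theta):=I+\sum_{n\ge1}\ \int_{0<t_1<\dots<t_n\le\ell}
  \Gamma(t_n,\theta)\cdots\Gamma(t_1,\theta)\,d\rho(t_1)\cdots d\rho(t_n).
\end{equation}
Then $U\in\W$, and with $L:=e^{m\gamma_0}$ one has
\[
  \norm{U-I}_\infty\le Lm\gamma_0,\qquad \norm{U'}_\infty\le Lm\gamma_1,\qquad
  \Var U'\le L(m\gamma_2+m^2\gamma_1^2).
\]
If $\Gamma$ is $C^1$ in a further parameter $\tau$, with
$\norm{\partial_\tau\Gamma}\le\gamma_3$, then so is $U$, and
$\norm{\partial_\tau U}\le Lm\gamma_3$.
\end{lemma}

\begin{proof}
By the product rule, the integrand of order $n$ has Lipschitz constant at
most $n\gamma_1\gamma_0^{n-1}$, and its derivative has variation at most
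$n\gamma_2\gamma_0^{n-1}+n(n-1)\gamma_1^2\gamma_0^{n-2}$. Its
$\tau$-derivative is bounded by $n\gamma_3\gamma_0^{n-1}$. These bounds can
be integrated; for the variation use Fubini's theorem and
\[
  \Var F'=\sup_{h>0}h^{-2}\int_0^1
  \norm{F(\theta+h)-2F(\theta)+F(\theta-h)}\,d\theta .
\]
The domain of integration has $\abs\rho^{\otimes n}$-measure at most
$m^n/n!$. Summing over $n$ gives the assertions.
\end{proof}

Such series arise from variation of constants, cf.\ \cite[Lemma~4.2]{SV}.

\begin{lemma}\label{lem:voc}
Let $E\in\R$, and let $\psi$ solve $H_\nu\psi=E\psi$ with
$w:=\Im(\bar\psi\psi')>0$. For a solution $u$ of $H_{\nu+\rho}u=Eu$ define
$c=(c_+,c_-)$ by
\[
  (u,u')=c_+(\psi,\psi')+c_-(\bar\psi,\bar\psi').
\]
Then $c(\ell)=Uc(0)$ for $\ell>0$, where $U\in\SU$ is given by
\eqref{eq:dyson} with
\begin{equation}\label{eq:Gamma}
  \Gamma(t)=\frac1{2iw}
  \begin{pmatrix}\abs{\psi(t)}^2&\bar\psi(t)^2\\
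  -\psi(t)^2&-\abs{\psi(t)}^2\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
We have $2iw\,c_+=\bar\psi u'-\bar\psi'u$ and
$-2iw\,c_-=\psi u'-\psi'u$. The distributional derivatives of the right hand
sides are $\bar\psi u\rho$ and $\psi u\rho$. Since $u$ is continuous,
$u(t)=c_+(t-)\psi(t)+c_-(t-)\bar\psi(t)$. Hence
\[
  c(x)=c(0)+\int_{(0,x]}\Gamma(t)c(t-)\,d\rho(t),
\]
and iteration gives \eqref{eq:dyson}. The matrix $U$ has determinant $1$
because Wronskians are constant. It preserves the relation $c_-=\bar c_+$,
which characterizes real solutions. Thus $U\in\SU$.
\end{proof}

A \emph{Floquet solution} at energy $E\in\R$ is a solution
$\psi(x)=e^{i\kappa x}p(x)$ of $H_{\mu_2}\psi=E\psi$ with $\kappa\in\R$, with
$p$ of period $1$, and with $w=\Im(\bar\psi\psi')>0$. It satisfies
\begin{equation}\label{eq:p}
  p''=-2i\kappa p'+(\kappa^2-E)p+p\mu_2,
\end{equation}
so $p\in\W$. The function $\psi_\theta(x):=e^{i\kappa x}p(x+\theta)$ is a
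solution for the potential $\mu_2(\cdot+\theta)$. Let $U(\theta)$ be the
matrix of Lemma~\ref{lem:voc} for $\psi_\theta$, $\rho=\mu_1$ and
$\ell=\alpha$. We define
\begin{equation}\label{eq:A}
  A(\theta):=R(\kappa\alpha)U(\theta),\qquad
  A_j(\theta):=A(\theta+(j-1)\alpha)\cdots A(\theta),\qquad A_0:=I.
\end{equation}

\begin{proposition}\label{prop:cocycle}
The function $A$ belongs to $\W$ and takes values in $\SU$. If\/
$\sup_{j\ge0}\norm{A_j}_\infty<\infty$, then $E\in\B(\mu_1,\mu_2)$.
\end{proposition}

\begin{proof}
The kernel \eqref{eq:Gamma} depends on $\theta$ only through $p(t+\theta)$,
so the first assertion follows from the two lemmas. Next,
$\mu^\theta(\cdot+\alpha)=\mu^{\theta+\alpha}$ and
$\psi_\theta(\cdot+\alpha)=e^{i\kappa\alpha}\psi_{\theta+\alpha}$. Hence the
vectors $v_j:=R(j\kappa\alpha)c(j\alpha)$ belonging to a solution of
$H_{\mu^\theta}u=Eu$ satisfy $v_{j+1}=A(\theta+j\alpha)v_j$ for all $j\in\Z$.
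The propagators of $c$ over intervals of length at most $\alpha$ are
uniformly bounded, and so are the change of variables $c\mapsto(u,u')$ and
its inverse. This gives the second assertion.
\end{proof}

At high energies we need quantitative information on the Floquet solution.

\begin{lemma}\label{lem:floquet}
Let $\norm{\mu_2}_\unif\le M$, and let $k_0$ be large in terms of $M$. For
$k\in[k_0,k_0+1]$ with $\abs{\sin k}\ge k_0^{-1/2}$ there is a Floquet
solution at energy $k^2$ with $w=k$, depending smoothly on $k$, such that
\begin{gather*}
  \abs{\kappa-k}+\abs{\partial_k\kappa-1}\lesssim k^{-1},\qquad
  \norm p_\infty+\norm{\partial_kp}_\infty\lesssim1,\\
  \norm{p'}_\infty\lesssim k^{1/2},\qquad \Var p'\lesssim k^{3/2}.
\end{gather*}
The constants depend only on $M$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:voc} with $\nu=0$, the solution $e^{ikx}$, and
$\rho=\mu_2$. The resulting matrices $U_x$ for the intervals $(0,x]$,
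$0\le x\le1$, satisfy $U_x=I+O(k^{-1})$ and $\partial_kU_x=O(k^{-1})$. Let
$(a,b)$ be the first row of the monodromy matrix $R(k)U_1$. Then $ae^{-ik}-1$
and $b$, as well as their $k$-derivatives, are $O(k^{-1})$. In particular,
$s:=\Im a$ satisfies $\abs s\ge\frac12k^{-1/2}$.

The monodromy matrix has the eigenvalue $\lambda$ of modulus $1$ and the
eigenvector $(1,v)$ given by
\[
  \lambda=\Re a+is\sqrt{1-\abs b^2/s^2},\qquad v=\bar b/(\lambda-\bar a).
\]
Here $\lambda-a=O(k^{-3/2})$ and $\partial_k(\lambda-a)=O(k^{-1})$. Thus
$\kappa:=k+\arg(\lambda e^{-ik})$ has the asserted properties. Since
$\abs{\lambda-\bar a}\ge\abs s$, we also obtain $v=O(k^{-1/2})$ and
$\partial_kv=O(1)$.

Let $\psi$ be the solution with $c(0)=(1-\abs v^2)^{-1/2}(1,v)$. It is a
Floquet solution with $w=k$. On $[0,1]$ we have $c_+=O(1)$,
$c_-=O(k^{-1/2})$ and $\partial_kc=O(1)$, and
\begin{align*}
  p(x)&=c_+(x)e^{i(k-\kappa)x}+c_-(x)e^{-i(k+\kappa)x},\\
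  p'(x)&=i(k-\kappa)c_+(x)e^{i(k-\kappa)x}-i(k+\kappa)c_-(x)e^{-i(k+\kappa)x}.
\end{align*}
This proves the bounds on $p$, $\partial_kp$ and $p'$. The bound on
$\Var p'$ follows from \eqref{eq:p}.
\end{proof}

\section{Estimates on derivatives of the iterates}

In this and the next section, $\alpha$ is irrational and $A\in\W$ is any
$\SU$-valued function satisfying
\begin{equation}\label{eq:hyp}
  \norm{A-R(\phi_0)}_\infty\le\eps,\qquad \norm{A'}_\infty\le\eps,\qquad
  \Var A'\le\eps^{-2}
\end{equation}
for some $\phi_0\in\R$ and $0<\eps\le\eps_0$. The number $\eps_0$ is a
sufficiently small absolute constant, and all implicit constants are
absolute. The iterates $A_j$ are defined as in \eqref{eq:A}. They satisfy
\begin{equation}\label{eq:comm}
  A_i(\theta+j\alpha)A_j(\theta)=A_j(\theta+i\alpha)A_i(\theta).
\end{equation}

Let $1=q_0<q_1<\cdots$ be the distinct denominators of the convergents of
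$\alpha$, and put $\eta_n:=\dist(q_n\alpha,\Z)$. We recall that $(\eta_n)$ is
decreasing, $\eta_n<1/q_{n+1}$ and $q_{n+2}\ge2q_n$. Modulo $1$, the points
$j\alpha$ with $0\le j<q_n$ have mutual distance at least $1/(2q_n)$, and
every point is within distance $2/q_n$ of one of them.

For the rest of this section we fix $N\in\N$ and assume that
\begin{equation}\label{eq:boot}
  \norm{A_j}_\infty\le3\qquad(0\le j\le N).
\end{equation}
Note that $\norm{g^{-1}}=\norm g$ for $g\in\SU$. We set
\[
  X_j:=A_j^{-1}A_j',\qquad \sigma_n:=\norm{X_{q_n}}_\infty/q_n .
\]
Our aim is to improve on the trivial bound $\sigma_n\lesssim\eps$.

\begin{lemma}\label{lem:X}
Let $l\le n$ and $q:=q_n\le N$.
\begin{itemize}
\item[\textup{(a)}] $\sigma_n\lesssim\eps$ and
$\sigma_n\lesssim\sigma_l+q_l/q$.
\item[\textup{(b)}]
$\norm{X_j}_\infty\lesssim\sum_{m\le n}q_{m+1}\sigma_m$ for
$0\le j\le\min\{N,q_{n+1}\}$.
\item[\textup{(c)}] For all $\theta,s\in\R$,
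\[
  \norm{X_q(\theta+s)-X_q(\theta)}
  \lesssim(1+q\abs s)\bigl(\eps^{-2}+q\sigma_l^2+q_l\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:hyp}, $\norm{X_1}_\infty\lesssim\eps$ and
$\Var X_1\lesssim\eps^{-2}$. The product rule gives
\[
  X_j=\sum_{0\le i<j}\xi_i,\qquad \xi_i:=A_i^{-1}X_1(\cdot+i\alpha)A_i .
\]
More generally,
$\xi_i+\dots+\xi_{i+r-1}=A_i^{-1}X_r(\cdot+i\alpha)A_i$. Hence, for indices
below $N$, a sum of $r$ consecutive terms is $O(\eps r)$, and a sum of $q_m$
consecutive terms is $O(q_m\sigma_m)$.

For (a), split $\{0,\dots,q-1\}$ into blocks of length $q_l$ and at most one
shorter block. For (b), split $\{0,\dots,j-1\}$ into blocks of length $q_n$,
then split the remainder into blocks of length $q_{n-1}$, and so on. At most
$q_{m+1}/q_m$ blocks of length $q_m$ occur.

(c) In the sense of measures,
\[
  dX_q=\sum_{j<q}A_j^{-1}\,dX_1(\cdot+j\alpha)\,A_j
  +\sum_{i<j<q}[\xi_j,\xi_i]\,d\theta .
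\]
The translates of an interval of length $\abs s$ by $j\alpha$, $0\le j<q$,
cover each point of $\R/\Z$ at most $O(1+q\abs s)$ times. So the first sum
contributes $O((1+q\abs s)\eps^{-2})$.

For the second sum we use the blocks from (a). The pairs $i<j$ lying in a
common block contribute $O(qq_l)$. The remaining pairs add up to a sum of
commutators of block sums, which is $O((q\sigma_l+q_l)^2)$. Thus the second
sum is $O(q(q\sigma_l^2+q_l))$, and (c) follows by integration.
\end{proof}

By part (c), $X_{q_n}$ is almost constant on short intervals. The next result
shows that \eqref{eq:comm} then forces it to be small, provided an earlier
iterate is elliptic.

\begin{proposition}\label{prop:gain}
Let $l\le m<n$, $q_n\le N$ and $0<\delta\le1$. Suppose that for each $\theta$
one can write $A_{q_m}(\theta)=PR(\phi)P^{-1}$ with $P\in\SU$, $\norm P\le2$
and $\abs{\sin\phi}\ge\delta$. Then
\[
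  \sigma_n\lesssim\frac1\delta\biggl(\frac{q_m}{q_n}\,\sigma_m
  +(1+q_n\eta_m)\Bigl(\frac1{\eps^2q_n}+\sigma_l^2+\frac{q_l}{q_n}\Bigr)\biggr).
\]
\end{proposition}

\begin{proof}
Put $q:=q_n$ and $V:=(1+q\eta_m)(\eps^{-2}+q\sigma_l^2+q_l)$. Let
$h=\pm\eta_m$ be congruent to $q_m\alpha$ modulo $1$. Fix $\theta$. We
conjugate all matrices by the constant matrix $P$ belonging to this $\theta$,
which changes norms by bounded factors. Thus we may assume
$A_{q_m}(\theta)=R(\phi)=:R$. Write
\[
  X_q(\theta)=\begin{pmatrix}i\tau&\zeta\\ \bar\zeta&-i\tau\end{pmatrix},
  \qquad
  A_q(\theta)=\begin{pmatrix}a&b\\ \bar b&\bar a\end{pmatrix}.
\]
By \eqref{eq:comm},
\begin{equation}\label{eq:comm2}
  A_q(\cdot+h)A_{q_m}=A_{q_m}(\cdot+q\alpha)A_q .
\end{equation}

(i) Taking logarithmic derivatives of \eqref{eq:comm2} at $\theta$ we obtain
\[
  X_{q_m}(\theta)+R^{-1}X_q(\theta+h)R
  =X_q(\theta)+A_q(\theta)^{-1}X_{q_m}(\theta+q\alpha)A_q(\theta).
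\]
By Lemma~\ref{lem:X}(c), replacing $X_q(\theta+h)$ with $X_q(\theta)$ costs
$O(V)$. The upper right entry of $R^{-1}X_q(\theta)R-X_q(\theta)$ is
$(e^{-2i\phi}-1)\zeta$. Therefore
\[
  \abs\zeta\lesssim\delta^{-1}(q_m\sigma_m+V).
\]

(ii) Since $A_{q_m}(\theta+q\alpha)=R+O(\eta_nq_m\sigma_m)$ and
$\eta_n\le\abs h$, identity \eqref{eq:comm2} itself gives
\[
  A_q(\theta+h)=RA_q(\theta)R^{-1}+O(\abs hq_m\sigma_m).
\]
On the other hand, integrating $A_q'=A_qX_q$ yields
\[
  A_q(\theta+h)=A_q(\theta)+hA_q(\theta)X_q(\theta)
  +O\bigl(\abs hV+h^2q^2\sigma_n^2\bigr),
\]
and $\abs hq^2\sigma_n^2\lesssim V$ by Lemma~\ref{lem:X}(a). Conjugation by
$R$ does not change the upper left entry of a matrix. Comparing these entries
we find $\abs{i\tau a+b\bar\zeta}\lesssim q_m\sigma_m+V$. As $\abs a\ge1$ and
$\abs b\lesssim1$, it follows that
$\abs\tau\lesssim\abs\zeta+q_m\sigma_m+V$.

Together, (i) and (ii) show
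$\norm{X_q(\theta)}\lesssim\delta^{-1}(q_m\sigma_m+V)$. Dividing by $q$
completes the proof.
\end{proof}

\section{Boundedness of the iterates}

The group $\SU$ acts by M\"obius transformations on the unit disc $\D$. These
are isometries for the hyperbolic metric $d$, and $d(0,g0)=2\ln\norm g$. If
$\abs{\tr g}<2$, then $g$ is \emph{elliptic}: it is conjugate in $\SU$ to
some $R(\phi)$ and has a unique fixed point $z(g)\in\D$. In this case we put
$s(g):=\abs{\sin\phi}$.

\begin{lemma}\label{lem:geo}
Let $g\in\SU$, $y\in\D$ and $r:=d(y,gy)\le1$.
\begin{itemize}
\item[\textup{(a)}] If $g$ is elliptic, then $d(y,z(g))\le r/s(g)$.
\item[\textup{(b)}] Let $0<\delta\le1$, $d(0,y)\le1$, $r\le\delta/20$ and
$\min_\pm\norm{g\pm I}\ge\delta$. Then $g$ is elliptic and
$s(g)\ge\delta/12$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The map $g$ is a rotation about $z(g)$ by the angle $2\phi$, so
$\sinh(r/2)=s(g)\sinh d(y,z(g))$.

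(b) Choose $P\in\SU$ with $P0=y$, so that $\norm P^2\le e$. Let $(a,b)$ be
the first row of $P^{-1}gP$. Then $\abs b=\sinh(r/2)\le\delta/20$, and
$\abs{a\pm1}+\abs b\ge\delta/e$ for both signs. Moreover,
$1-(\Re a)^2=(\Im a)^2-\abs b^2$, so for one of the signs
\[
  \abs{a\pm1}\le\abs{\Im a}+(\Im a)^2+\abs b^2 .
\]
This rules out $\abs{\Im a}\le\delta/10$. Hence
$1-(\Re a)^2\ge\delta^2/100-\delta^2/400\ge(\delta/12)^2$.
\end{proof}

We define
\[
  \beta_n:=\eps^{1/2}\,2^{-n/100},\qquad \delta_n:=\beta_n^{1/4},
\]
and we call $n\ge0$ \emph{resonant} if
$\min_\pm\norm{A_{q_n}(0)\pm I}<\delta_n$.

\begin{proposition}\label{prop:bounded}
Let $N\in\N$, and suppose that no $n$ with $q_n\le N$ is resonant. Then
$\norm{A_j}_\infty\le2$ for $0\le j\le N$.
\end{proposition}

\begin{proof}
Since $\norm A_\infty\le1+\eps$, the bound $2$ for $j\le N-1$ implies
\eqref{eq:boot}. By induction on $N$ we may therefore assume \eqref{eq:boot}.
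We prove the following statements for all $n$ with $q_n\le N$, by induction
on $n$.
\begin{itemize}
\item[$(\mathrm S_n)$] $\sigma_n\le\beta_n$.
\item[$(\mathrm E_n)$] For all $\theta$, the matrix $A_{q_n}(\theta)$ is
elliptic with $s(A_{q_n}(\theta))\ge\delta_n/120$, and its fixed point
$z_n(\theta)$ satisfies $d(z_n(\theta),z_{n-1}(\theta))\le\beta_n^{1/3}$.
Here $z_{-1}:=0$.
\end{itemize}
Note that $(\mathrm E_0),\dots,(\mathrm E_n)$ imply
$d(0,z_n(\theta))\le\sum_m\beta_m^{1/3}\le\frac14$.

(i) \emph{The case $n=0$.} Statement $(\mathrm S_0)$ follows from
$\sigma_0\lesssim\eps$. By \eqref{eq:hyp}, $A(\theta)$ moves $0$ by
$O(\eps)$, and $\norm{A(\theta)\pm I}\ge\delta_0-\eps\ge\delta_0/10$. Thus
Lemma~\ref{lem:geo} gives $(\mathrm E_0)$.

(ii) \emph{Almost invariance of $z_n$.} Suppose that $(\mathrm S_m)$ and
$(\mathrm E_m)$ hold for $m\le n$, and let $j\le\min\{N,q_{n+1}\}$. By
Lemma~\ref{lem:X}(b) and $q_{m+2}\ge2q_m$,
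\begin{equation}\label{eq:Xj}
  \norm{X_j}_\infty\lesssim\sum_{m\le n}q_{m+1}\beta_m\lesssim q_{n+1}\beta_n .
\end{equation}
If $d(0,z)\le1$, then the curve $\theta\mapsto A_j(\theta)z$ has hyperbolic
speed $O(\norm{X_j}_\infty)$. Put $y:=A_j(\theta)z_n(\theta)$. By
\eqref{eq:comm},
\[
  A_{q_n}(\theta+j\alpha)\,y=A_j(\theta+q_n\alpha)\,z_n(\theta).
\]
The distance of this point from $y$ is
$O(\eta_nq_{n+1}\beta_n)=O(\beta_n)$. Lemma~\ref{lem:geo}(a) now yields
\begin{equation}\label{eq:inv}
  d\bigl(A_j(\theta)z_n(\theta),\,z_n(\theta+j\alpha)\bigr)
  \lesssim\beta_n/\delta_n=\beta_n^{3/4}.
\end{equation}

(iii) \emph{Proof of $(\mathrm E_{n+1})$.} In the situation of (ii) let
$q:=q_{n+1}\le N$. By $(\mathrm S_n)$, the matrix $A_{q_n}(\theta+q\alpha)$
moves $z_n(\theta)$ by $O(\eta_{n+1}q_n\beta_n)=O(\beta_n)$. Hence
$d(z_n(\theta+q\alpha),z_n(\theta))\lesssim\beta_n^{3/4}$, and
\eqref{eq:inv} with $j=q$ gives
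\[
  d\bigl(A_q(\theta)z_n(\theta),\,z_n(\theta)\bigr)\lesssim\beta_n^{3/4}.
\]
Next choose $0\le j<q$ such that $j\alpha$ is within distance $2/q$ of
$\theta$ modulo $1$. By \eqref{eq:Xj} and \eqref{eq:comm},
\begin{align*}
  A_q(\theta)&=A_q(j\alpha)+O(\beta_n)
  =A_j(q\alpha)A_q(0)A_j(0)^{-1}+O(\beta_n)\\
  &=A_j(0)A_q(0)A_j(0)^{-1}+O(\beta_n).
\end{align*}
Since $n+1$ is not resonant, we infer
$\norm{A_q(\theta)\pm I}\ge\delta_{n+1}/9-O(\beta_n)\ge\delta_{n+1}/10$.
By Lemma~\ref{lem:geo}, $A_q(\theta)$ is elliptic with
$s(A_q(\theta))\ge\delta_{n+1}/120$, and
$d(z_{n+1}(\theta),z_n(\theta))\lesssim\beta_n^{1/2}$. For small $\eps_0$
this implies $(\mathrm E_{n+1})$.

(iv) \emph{Proof of $(\mathrm S_n)$ from the statements with smaller index.}
Write $\beta:=\beta_n$ and $q:=q_n$. If $\beta\ge\eps^{3/4}$, then
$\sigma_n\lesssim\eps$ suffices. So let $\beta<\eps^{3/4}$, that is,
$2^{-n/100}<\eps^{1/4}$. Then $\beta\ge2^{-3n/100}$, and hence
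\[
  q\ge2^{(n-1)/2}\gtrsim\beta^{-16},\qquad \eps^{-2}\le\beta^{-3}.
\]
Let $m$ be the largest index with $q_m\le\beta^{1/2}q$, and let $l$ be the
largest index with $q_l\le\beta^2q$. These exist, and $l\le m<n$. By
maximality, $q\eta_m<q/q_{m+1}<\beta^{-1/2}$ and
$2^{(n-l-2)/2}\le q/q_{l+1}<\beta^{-2}$. The latter gives
\[
  \sigma_m,\sigma_l\le\beta_l=2^{(n-l)/100}\beta\lesssim\beta^{0.96}.
\]
By $(\mathrm E_m)$, Proposition~\ref{prop:gain} applies with
$\delta=\beta^{1/4}/120$. We obtain
\[
  \sigma_n\lesssim\beta^{-1/4}\Bigl(\beta^{1/2}\beta^{0.96}
  +\beta^{-1/2}\bigl(\beta^{13}+\beta^{1.92}+\beta^2\bigr)\Bigr)
  \lesssim\beta^{1.17}.
\]
For small $\eps_0$ this implies $(\mathrm S_n)$, and the induction on $n$ is
complete.

(v) Finally, let $n$ be the largest index with $q_n\le N$. Then
\eqref{eq:inv} holds for all $j\le N$. It follows that
$d(0,A_j(\theta)0)\le\frac14+O(\beta_n^{3/4})+\frac14\le1$, so
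$\norm{A_j(\theta)}\le e^{1/2}\le2$.
\end{proof}

In a family of cocycles whose rotation angle increases with the parameter,
resonances are rare.

\begin{proposition}\label{prop:family}
Let $J$ be a compact interval, and for $t\in J$ let $A^t$ satisfy
\eqref{eq:hyp}, where $\phi_0$ may depend on $t$. Assume that $A^t(\theta)$
is $C^1$ in $t$, and that
\begin{equation}\label{eq:twist}
  \norm{A^t(\theta)^{-1}\partial_tA^t(\theta)-\omega(t)D}\le\tfrac1{400}
  \qquad(t\in J,\ \theta\in\R)
\end{equation}
with $\frac14\le\omega(t)\le2$. Then $\sup_j\norm{A^t_j}_\infty\le2$ for all
$t\in J$ outside a set of measure $O((1+\abs J)\eps^{1/8})$.
\end{proposition}

\begin{proof}
Let $S_n$ be the set of $t$ for which $n$ is the smallest resonant index. By
Proposition~\ref{prop:bounded} and $\sum_n\delta_n\lesssim\eps^{1/8}$, it
suffices to show $\abs{S_n}\lesssim(1+\abs J)\delta_n$.

Put $q:=q_n$. We divide $J$ into $O(1+q\abs J)$ intervals of length at most
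$c/q$, where $c$ is a small absolute constant. Let $J_0$ be one of them, and
suppose that it contains a point $t_0\in S_n$.
Proposition~\ref{prop:bounded} gives $\norm{A_j^{t_0}}_\infty\le2$ for $j<q$,
and hence $\norm{A_j^{t_0}}_\infty\le3$ for $j\le q$. For $t\in J_0$ we have
$\norm{A^t-A^{t_0}}_\infty\lesssim c/q$. Expanding the product in powers of
this difference, we find $A_j^t=A_j^{t_0}+O(c)$ for $j\le q$. In particular,
$\norm{A_j^t}_\infty\le4$ for $j\le q$, and $A_q^t(0)=\pm I+O(c+\delta_n)$
with a fixed sign on $J_0$.

Now consider
\[
  Y:=A_q^t(0)^{-1}\partial_tA_q^t(0)
  =\sum_{j<q}A_j^t(0)^{-1}\,
  \bigl(A^t(j\alpha)^{-1}\partial_tA^t(j\alpha)\bigr)\,A_j^t(0).
\]
Clearly $\norm Y\lesssim q$. If $g\in\SU$ has first row $(a,b)$, then the
upper left entry of $g^{-1}Dg$ is $i(\abs a^2+\abs b^2)$. Hence
\eqref{eq:twist} implies $\Im Y_{11}\ge q(\frac14-\frac{16}{400})\ge q/5$.
Therefore the function $f(t):=\Im A_q^t(0)_{11}$ satisfies
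\[
  \pm f'(t)\ge q/5-O((c+\delta_n)q)\ge q/10\qquad(t\in J_0).
\]
Since $\abs f\le\delta_n$ on $S_n$, we conclude
$\abs{S_n\cap J_0}\le20\delta_n/q$. It remains to sum over the intervals.
\end{proof}

\section{Absolutely continuous spectrum}

We first recall how bounded transfer matrices determine the spectral type.
The argument is that of \cite{Si}; for Weyl theory with measure coefficients
we refer to \cite{BR,ET}.

\begin{lemma}\label{lem:ac}
Let $S\subseteq\R$ be a Borel set such that
$\sup_{x,y}\norm{T_{\mu,E}(x,y)}<\infty$ for each $E\in S$. Then the singular
part of $H_\mu$ gives no weight to $S$, and the absolutely continuous part
has multiplicity two at almost every point of $S$.
\end{lemma}

\begin{proof}
Let $E\in S$, let $K$ be the supremum, and let $z=E+it$ with $0<t\le1$.
Variation of constants and Gronwall's inequality give
$\norm{T_{\mu,z}(x,0)^{\pm1}}\le Ke^{Kt\abs x}$. Let $u_\pm$ be the solutions
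that are square integrable at $\pm\infty$, normalized by $u_\pm(0)=1$, and
put $m_\pm(z):=\pm u_\pm'(0)$. On every interval of length $1$ the $L_2$-norm
of $u_\pm'$ is at most a constant times that of $u_\pm$
\cite[Lemma~3.4]{SV}. Hence, with constants independent of $t$,
\[
  \Im m_\pm=t\int_{\R_\pm}\abs{u_\pm}^2
  \gtrsim t\int_{\R_\pm}\bigl(\abs{u_\pm}^2+\abs{u_\pm'}^2\bigr)
  \gtrsim1+\abs{m_\pm}^2 .
\]
So $m_\pm(E+it)$ stay in a compact subset of the open upper half-plane as
$t\downarrow0$. Consequently the Weyl matrix of $H_\mu$ stays bounded, and
the determinant $\Im m_+\Im m_-/\abs{m_++m_-}^2$ of its imaginary part stays
away from zero. The first property excludes a singular part on $S$. The
second shows that the density of the spectral matrix measure has rank two
almost everywhere on $S$.
\end{proof}

The following theorem is the main result of the paper. By scaling it is no
restriction that the longer of the two periods equals $1$.

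\begin{theorem}\label{thm:main}
For every $M>0$ there is $C>0$ with the following property. Let
$\alpha\in(0,1)$ be irrational, and let $\mu_1$ and $\mu_2$ be real measures
of period $\alpha$ and $1$, respectively, with
$\norm{\mu_1}_\unif,\norm{\mu_2}_\unif\le M$. Then
\[
  \bigl|\{k\in[k_0,k_0+1];\ k^2\notin\B(\mu_1,\mu_2)\}\bigr|\le Ck_0^{-1/16}
  \qquad(k_0\ge1).
\]
For every $\theta\in\R$, the operator $H_{\mu^\theta}$ is purely absolutely
continuous on $\B(\mu_1,\mu_2)$, with multiplicity two.
\end{theorem}

\begin{proof}
The last assertion is Lemma~\ref{lem:ac}. In the proof of the estimate,
constants depend only on $M$, and we may assume that $k_0$ is large.
Replacing $\alpha$ by an integer multiple, we may also assume
$\frac12<\alpha<1$.

The set of $k\in[k_0,k_0+1]$ with $\abs{\sin k}<k_0^{-1/2}$ has measure
$O(k_0^{-1/2})$. Its complement in $[k_0,k_0+1]$ consists of at most two
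intervals; let $J$ be one of them. For $k\in J$ define $A^k$ by \eqref{eq:A},
using the Floquet solution of Lemma~\ref{lem:floquet}. The entries of the
kernel \eqref{eq:Gamma} are, up to sign and complex conjugation,
\[
  \frac{\abs{p(t+\theta)}^2}{2ik}\quad\text{and}\quad
  \frac{e^{2i\kappa t}p(t+\theta)^2}{2ik}\qquad(0<t\le\alpha).
\]
Thus Lemma~\ref{lem:dyson} applies, with $\tau=k$ and
\[
  m\le M,\qquad\gamma_0,\gamma_3\lesssim k^{-1},\qquad
  \gamma_1\lesssim k^{-1/2},\qquad\gamma_2\lesssim k^{1/2}.
\]
It follows that
\[
  \norm{A^k-R(\kappa\alpha)}_\infty\lesssim k^{-1},\qquad
  \norm{(A^k)'}_\infty\lesssim k^{-1/2},\qquad
  \Var(A^k)'\lesssim k^{1/2}.
\]
So \eqref{eq:hyp} holds with $\eps=C_1k_0^{-1/2}$, for a suitable
$C_1=C_1(M)$ and all large $k_0$. Furthermore,
\[
  (A^k)^{-1}\partial_kA^k
  =\alpha\,\partial_k\kappa\;U^{-1}DU+U^{-1}\partial_kU
  =\alpha D+O(k^{-1}),
\]
which gives \eqref{eq:twist} with $\omega=\alpha$. By
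Propositions~\ref{prop:family} and~\ref{prop:cocycle} we have
$k^2\in\B(\mu_1,\mu_2)$ for all $k\in J$ outside a set of measure
$O(\eps^{1/8})=O(k_0^{-1/16})$.
\end{proof}

\begin{corollary}
Let $\mu$ be the sum of two periodic real measures, with arbitrary periods.
Then $\sigma_{\mathrm{ac}}(H_\mu)\ne\emptyset$, and
\[
  \bigl|[0,E]\setminus\sigma_{\mathrm{ac}}(H_\mu)\bigr|=O(E^{31/32})
  \qquad(E\to\infty).
\]
\end{corollary}

\begin{proof}
If the periods are incommensurate, rescale so that the longer one is $1$.
Then sum the estimate of Theorem~\ref{thm:main} over the integers
$k_0\le\sqrt E$, taking into account that $d(k^2)=2k\,dk$. If the periods are
commensurate, then $\mu$ is periodic, and after rescaling we apply the same
theorem with $\mu_1=0$ and $\mu_2=\mu$.
\end{proof}

The same method works at all energies if one of the summands is small. Let
$\Delta(E):=\tr T_{\mu_2,E}(1,0)$ be the discriminant of $\mu_2$.

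\begin{theorem}\label{thm:small}
Let $\mu_1$ and $\mu_2$ be real measures of period $\alpha$ and $1$, where
$\alpha>0$ is irrational. Let $J$ be a compact interval on which
$\abs\Delta<2$. Then
\[
  \bigl|J\setminus\B(\lambda\mu_1,\mu_2)\bigr|=O(\abs\lambda^{1/8})
  \qquad(\lambda\to0).
\]
\end{theorem}

\begin{proof}
On $J$ there is a Floquet solution depending smoothly on $E$, and
$\Delta=2\cos\kappa$. Lemma~\ref{lem:voc}, with $\rho$ a small multiple of
Lebesgue measure, gives
$\partial_E\Delta=-w^{-1}\sin\kappa\int_0^1\abs\psi^2$. Hence
$\partial_E\kappa=(2w)^{-1}\int_0^1\abs\psi^2>0$, and we can use
$t=\alpha\kappa$ as the parameter. In Lemma~\ref{lem:dyson} the numbers
$\gamma_0,\dots,\gamma_3$ are now bounded on $J$, while
$m=O(\abs\lambda)$. For small $\lambda\ne0$ we thus obtain \eqref{eq:hyp}
with $\eps=O(\abs\lambda)$, and \eqref{eq:twist} with $\omega=1$. The
assertion follows from Propositions~\ref{prop:family}
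and~\ref{prop:cocycle}.
\end{proof}

We illustrate the results with the incommensurate Kronig--Penney model.

\begin{example}
Let $a,b,x_0\in\R$, let $\alpha>0$ be irrational, and let
\[
  \mu=a\sum_{n\in\Z}\delta_{x_0+n\alpha}+b\sum_{n\in\Z}\delta_n .
\]
Then $H_\mu$ has absolutely continuous spectrum of density one in
$[0,\infty)$, however large $\abs a$ and $\abs b$ are. If there are $B>0$ and
fractions with $\abs{\alpha-p_m/q_m}\le Bm^{-q_m}$ for all $m\in\N$, then
$H_\mu$ has no eigenvalues by \cite[Example~5.8]{SV}. Theorem~\ref{thm:main}
shows that the spectrum is nevertheless not purely singular continuous. The
same conclusion holds for all sums of two periodic real potentials treated
in \cite{DSt,Se,SV}.
\end{example}

\section{Sharpness of the result}

The exceptional set in Theorem~\ref{thm:main} cannot be dispensed with. Take
$\mu_1=0$ and $\mu_2=\sum_{n\in\Z}\delta_n$, so that
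$\Delta(k^2)=2\cos k+k^{-1}\sin k$. For $k=\pi n+t$ with $0<t<\pi$ one has
$\abs{\Delta(k^2)}>2$ as soon as $\tan(t/2)<1/(2k)$. For $k_0=\pi n$ the
exceptional set therefore has measure at least $1/(2k_0)$. So the best
exponent in the theorem lies between $1/16$ and $1$; we have not tried to
optimize it.

The restriction to high energies or small coupling is needed as well. For
$K^2(\cos x+\cos(\alpha x+\theta))$ with $\alpha$ Diophantine and $K$ large,
the spectrum near its bottom is pure point for almost every $\theta$
\cite{FSW}.

Finally, the potential has to be a sum. If it is only assumed to be of the
form $F(x/\alpha,x+\theta)$ with $F$ continuous on the torus $\R^2/\Z^2$,
then for each irrational $\alpha$ the absolutely continuous spectrum is empty
for generic $F$ \cite{DL}. Theorem~\ref{thm:main} shows that no $F$ of the
form $F_1(x_1)+F_2(x_2)$ has this property.

\begin{remark}
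Two questions are not answered here. We do not determine the spectral type on
the exceptional set, so we do not claim that the spectrum is purely
absolutely continuous on a half-line. Also, Sections~3 and~4 rely on the base
rotation being one-dimensional, and they do not apply to sums of three or
more periodic measures.
\end{remark}

\end{document}
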